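\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{enumerate}
\usepackage{amsthm}

\newcommand{\BB}{{\mathbb B}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Sieg}{{\mathfrak H}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{corollary}{\bf Corollary}

\begin{document}

\title[Small deformations of Oka manifolds]{Small deformations of projective Oka manifolds need not be Oka}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Oka fibres in a holomorphic family of compact complex manifolds are parametrised by a $G_\delta$ set, and Forstneri\v c and L\'arusson asked whether this set is always open. We show that it is not, even for families of projective manifolds. Using equivariant sprays on $\CC^n$, we obtain Oka manifolds from lattices with Gaussian rational periods, and we prove that an arbitrarily small change of the periods can destroy the Oka property. This gives a projective family over the disc whose only Oka fibre is the central one, and a projective family over a ball whose Oka fibres form a dense set of measure zero. Finally we deduce that the Oka property of a projective manifold need not survive conjugation by a field automorphism of $\CC$.
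\end{abstract}

\maketitle

\section{Introduction}
\label{sec_introduction}

\noindent
Modern Oka theory, which began with Gromov's paper \cite{Gromov:1989}, studies complex manifolds that receive an abundance of holomorphic maps from Stein manifolds. Accounts of the theory may be found in \cite{Forstneric:2017,Forstneric:2011}, and many recently discovered examples in \cite{An:2026a,An:2026b}.

We recall that a complex manifold $X$ is \emph{Oka} if, for all $k$ and all compact convex sets $K \subset \CC^k$, holomorphic maps from neighbourhoods of $K$ to $X$ are uniform limits on $K$ of entire maps $\CC^k \to X$. A \emph{spray} on $X$ is a holomorphic map to $X$ from a holomorphic vector bundle over $X$ that restricts to the identity on the zero section. If there is a spray whose restriction to each fibre is submersive at the origin, then $X$ is called \emph{elliptic}. Elliptic manifolds are Oka \cite{Gromov:1989}, and the converse holds for projective manifolds \cite{Forstneric:2025}. An Oka manifold $X$ of dimension $n$ is \emph{dominable}, meaning that some holomorphic map $\CC^n \to X$ has rank $n$ at some point.

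By a \emph{family} we mean a proper holomorphic submersion $\mathscr X \to B$ with connected fibres $X_t$. The family is \emph{projective} if $\mathscr X$ is embedded over $B$ in some $B \times \PP^r$. Brody \cite{Brody:1978} proved that the Kobayashi hyperbolic fibres of a family correspond to an open subset of $B$. Since the Oka property is an opposite of hyperbolicity, one would like to know whether it has the same stability. L\'arusson \cite{Larusson:2012} proved that the \emph{Oka locus} $\{t \in B : X_t \text{ is Oka}\}$ of any family is a $G_\delta$ set. Forstneri\v c and L\'arusson \cite{Forstneric:2014} used non-K\"ahler surfaces to show that it need not be closed, and asked whether it is always open \cite[Sec.\ 1]{Forstneric:2014}. Several classes of manifolds that are stable under deformation are known to consist of Oka manifolds, among them tori, rationally connected manifolds \cite[Thm.\ 1.10]{An:2026a} and K3 surfaces \cite{OpenAI:2026} (see also \cite{Xie:2026}). To my knowledge the general question has remained open. In this paper we give a negative answer.

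In Ritter's proof \cite{Ritter:2013} that affine quotients $\CC^n/\Gamma$ are elliptic, the spray $(z,w) \mapsto z + w$ is made equivariant by a suitable action of $\Gamma$ on the variable $w$. In Section \ref{sec_quotients} we use a similar action that depends on $z$. The spray can then be damped by theta functions so as to avoid a given subvariety of codimension two in a torus, provided that the periods of the torus lie in $\QQ(i)$. Together with a recent theorem of An, Du, Guo, Wang and Xie \cite{An:2026a}, this supplies our Oka fibres.

The construction needs complex lines that close up in the torus. In Section \ref{sec_lattices} we show that when the periods move in almost any direction, all such lines disappear at once, and every complex line spreads out at a polynomial rate whose exponent is the same for all the perturbed lattices. In Section \ref{sec_entiremaps} we turn this rate into an obstruction to dominability that can be imposed on a whole family at the same time.

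In Section \ref{sec_deformations} we combine these results to prove our main result, Theorem \ref{thm_main}. It gives a projective family over the disc whose central fibre is Oka and whose other fibres are not even dominable. It also gives a projective family whose Oka locus is dense and of measure zero, so that L\'arusson's theorem identifies the best possible Borel class. As a consequence, a projective Oka manifold and a non-dominable one can be isomorphic as abstract schemes.

\section{Oka quotients of domains in $\CC^n$}
\label{sec_quotients}

\noindent
A \emph{lattice} in $\CC^n$ will always be a discrete subgroup of rank $2n$, and a subset of a complex manifold is \emph{Zariski open} if its complement is a closed analytic subvariety. The aim of this section is the following result.

\begin{theorem}
\label{thm_rational}
Let $\Lambda \subset \QQ(i)^n$ be a lattice in $\CC^n$, $n \geq 2$, and let $X$ be a connected complex manifold. Suppose there is a holomorphic map $p : X \to \CC^n/\Lambda$ that is biholomorphic over the complement of a subvariety $Z \subset \CC^n/\Lambda$ of codimension at least two. Then $X$ is Oka.
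\end{theorem}

We will use three general facts. The first is Kusakabe's criterion \cite{Kusakabe:2021}: a manifold $Y$ is Oka if for every holomorphic map $f$ from a neighbourhood of a compact convex set $K \subset \CC^k$ to $Y$ there are a neighbourhood $U$ of $K$ and a holomorphic map $s : U \times \CC^N \to Y$ such that, for all $x \in U$, we have $s(x,0) = f(x)$ and $s(x,\cdot)$ is a submersion at $0$. The second is that the Oka property passes down covering maps \cite[Cor.\ 3.7]{Forstneric:2011}. The third is that a complex manifold with a dense Zariski open Oka subset is Oka \cite[Thm.\ 1.9]{An:2026a}.

Let $\Gamma \subset \Aut(\CC^n)$ act freely and properly discontinuously. Ritter \cite[Prop.\ 1]{Ritter:2013} observed that a spray $(z,w) \mapsto \sigma_z(w)$ on $\CC^n$ descends to a flat bundle over $\CC^n/\Gamma$ if $\sigma_{\gamma(z)} \circ \mu_\gamma = \gamma \circ \sigma_z$ for a linear representation $\mu$ of $\Gamma$. We keep this identity, but take $w$ to be a single variable and allow $\mu_\gamma$ to be a function of $z$. The sprays may then be stationary along a hypersurface, which is what enables them to avoid $Z$.

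\begin{proposition}
\label{prop_quotients}
Let $\Gamma \subset \Aut(\CC^n)$ act freely and properly discontinuously. Let $V_1,\dots,V_n$ be complete holomorphic vector fields on $\CC^n$ that are linearly independent at some point, and write $\sigma^j_z(w)$ for the image of $z$ under the flow of $V_j$ at time $w \in \CC$. Suppose that for each $j$ and each $\gamma \in \Gamma$ there is a holomorphic function $\mu^j_\gamma : \CC^n \to \CC^*$ with
\begin{equation}
\label{eq_equivariance}
	\sigma^j_{\gamma(z)}\big(\mu^j_\gamma(z)\, w\big) = \gamma\big(\sigma^j_z(w)\big)\,, \quad z \in \CC^n\,,\ w \in \CC\,.
\end{equation}
Then there is a nonempty $\Gamma$-invariant Zariski open set $\Omega \subset \CC^n$, containing no common zero of $V_1,\dots,V_n$, such that $\Omega/\Gamma$ is Oka.
\end{proposition}

\begin{proof}
Let $G \subset \Aut(\CC^n)$ be the group generated by the flows of the $V_j$, and let $\Omega_0$ be the set on which the $V_j$ are linearly independent. Then $\Omega_0$ is Zariski open, dense and connected. The $G$-orbit of any point of $\Omega_0$ is open, so $\Omega_0$ lies in a single orbit $\Omega$, and this is the only open orbit. Its complement $\bigcap_{g \in G} g(\CC^n \setminus \Omega_0)$ is a subvariety. A common zero of the $V_j$ is fixed by $G$ and so does not lie in $\Omega$. By \eqref{eq_equivariance}, each $\gamma \in \Gamma$ maps flow lines of $V_j$ onto flow lines of $V_j$. Hence $\Gamma$ permutes the $G$-orbits and preserves $\Omega$.

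The complete vector fields $g_* V_j$, $g \in G$, span the tangent space at every point of $\Omega$, and finitely many of them suffice near any given compact subset. Composing their flows gives a spray $\Omega \times \CC^N \to \Omega$ that is fibrewise submersive at the origin near that subset. By Kusakabe's criterion $\Omega$ is Oka, and therefore so is $\Omega/\Gamma$.
\end{proof}

We apply this to shears of the kind used by Gromov \cite{Gromov:1989} for complements of algebraic subvarieties of $\CC^n$, with theta functions in place of polynomials.

\begin{proof}[Proof of Theorem \ref{thm_rational}]
Let $\pi_j : \CC^n \to \CC^{n-1}$ forget the $j$-th coordinate. Since $\Lambda$ is commensurable with $\ZZ[i]^n$, the group $\pi_j(\Lambda)$ is a lattice commensurable with $\ZZ[i]^{n-1}$, and so $\CC^{n-1}/\pi_j(\Lambda)$ is projective. The image of $Z$ in this torus is a subvariety of dimension at most $n-2$, hence is contained in an effective divisor. The pullback of this divisor to $\CC^{n-1}$ is the divisor of an entire function. Composing with $\pi_j$ we obtain an entire function $\theta_j \not\equiv 0$ on $\CC^n$ that is independent of $z_j$, vanishes on the preimage of $Z$, and has a $\Lambda$-invariant divisor.

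The vector field $V_j = \theta_j\, \partial/\partial z_j$ is complete, with flow
\[
	\sigma^j_z(w) = z + w\, \theta_j(z)\, e_j\,,
\]
where $e_j$ is the $j$-th standard basis vector. For translation by $\lambda \in \Lambda$, condition \eqref{eq_equivariance} holds with the nowhere vanishing entire function $\mu^j_\lambda(z) = \theta_j(z)/\theta_j(z + \lambda)$. Proposition \ref{prop_quotients} now gives a nonempty Zariski open Oka subset of $\CC^n/\Lambda$ that is disjoint from $Z$. Its preimage under $p$ is a dense Zariski open Oka subset of $X$, so $X$ is Oka.
\end{proof}

Note that \cite[Thm.\ 1.9]{An:2026a} enters only in the last sentence of the proof. It is not needed in order to see that $X$ is dominable.

\section{Lattices of Diophantine type}
\label{sec_lattices}

\noindent
For the lattices in Theorem \ref{thm_rational}, each coordinate axis is spanned over $\RR$ by two lattice vectors. In this section we consider lattices for which no complex line comes close to lying in the real span of three.

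Let $\nu \geq 1$. We say that a lattice $\Lambda \subset \CC^d$ is \emph{of type $\nu$} if there is $c > 0$ such that
\begin{equation}
\label{eq_type}
	\max_{\zeta \in \CC,\, |\zeta| = 1} \dist(\zeta u, W) \geq c H^{-\nu}
\end{equation}
whenever $u \in \CC^d$ is a unit vector, $H \geq 1$, and $W$ is the real span of at most three vectors of $\Lambda$ of length at most $H$. If $\Lambda$ is of type $\nu$ then so is $\Lambda \times \Lambda$, as we see by projecting to a factor in which $u$ has length at least $1/\sqrt{2}$.

The following is a quantitative form of Kronecker's theorem for such lattices. It is important for us that the exponent does not depend on $c$, because $c$ tends to zero as $\Lambda$ approaches a lattice of the kind in Theorem \ref{thm_rational}.

\begin{lemma}
\label{lem_kronecker}
Let $\Lambda \subset \CC^d$ be a lattice of type $\nu$ and put
\[
	\kappa = \kappa(d,\nu) = (2d+2)(1 + \nu + \nu^2 + \nu^3)\,.
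\]
There is $\delta_0 > 0$ such that for every $\delta \in (0,\delta_0)$ and every unit vector $u \in \CC^d$ there is a real 4-dimensional subspace $S \subset \CC^d$ with the following property. For each $x \in S$ with $|x| \leq 1$ there are $\lambda \in \Lambda$ and $\zeta \in \CC$ satisfying
\[
	|\zeta| \leq \delta^{-\kappa}\,, \qquad |\zeta u + \lambda - x| \leq 3\delta\,.
\]
\end{lemma}

\begin{proof}
Throughout, $\delta < 1$ is small in terms of $\Lambda$ alone. The torus $\CC^d/\Lambda$ is covered by at most $\delta^{-2d-1}$ sets of diameter at most $\delta$. By the pigeonhole principle, for each $y \in \CC^d$ there is an integer $q$ with $1 \leq q \leq \delta^{-2d-1}$ such that $qy$ is within $\delta$ of $\Lambda$.

Put $\kappa_0 = 0$ and $\kappa_{j+1} = \nu\kappa_j + 2d + 2$, so that $\kappa_4 = \kappa$. We first find $\RR$-linearly independent vectors $\lambda_1, \lambda_2, \lambda_3 \in \Lambda$, each within $\delta$ of $\CC u$, with $|\lambda_j| \leq \delta^{-\kappa_j}$. Suppose that $0 \leq j \leq 2$ and that $\lambda_1,\dots,\lambda_j$ have been found, with real span $W_j$. By \eqref{eq_type} there is $y \in \CC u$ with $\dist(y,W_j) = 1$ and $|y| \leq c^{-1}\delta^{-\nu\kappa_j}$. Take $q$ as above and let $\lambda_{j+1} \in \Lambda$ be within $\delta$ of $qy$. Then $\dist(\lambda_{j+1},W_j) \geq q - \delta > 0$ and $|\lambda_{j+1}| \leq \delta^{-\kappa_{j+1}}$, as required.

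Let $W = W_3$ and $H = \delta^{-\kappa_3}$. Let $Q$ be the orthogonal projection of $\CC^d$ onto $(\CC u)^\perp$. The real linear map $Q|_W$ has singular values $s_1 \geq s_2 \geq s_3$, with corresponding orthonormal basis $w_1, w_2, w_3$ of $W$. Every unit vector in the plane $\RR w_2 + \RR w_3$ is within $s_2$ of the plane $\CC u$. As these planes have the same real dimension, the same is true with their roles exchanged, both maximal distances being the sine of the larger principal angle. Hence $s_2 \geq cH^{-\nu}$ by \eqref{eq_type}. In particular
\[
	S = \CC u \oplus \RR\, Qw_1 \oplus \RR\, Qw_2
\]
has real dimension 4.

Let $x \in S$ with $|x| \leq 1$. Then $Qx = Qw$ for some $w = \sum t_j \lambda_j \in W$ with $|w| \leq 1/s_2$. Put $\lambda = \sum \lfloor t_j \rfloor \lambda_j$ and let $\zeta u$ be the orthogonal projection of $x - \lambda$ to $\CC u$. We obtain $|\zeta u + \lambda - x| = |Q(w - \lambda)| \leq 3\delta$ and $|\zeta| \leq 1 + c^{-1}H^\nu + 3H \leq \delta^{-\kappa}$.
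\end{proof}

We next show that lattices of one fixed type are plentiful. Let $\Sieg$ be the Siegel space of symmetric complex $4 \times 4$ matrices with positive definite imaginary part, an open subset of $\CC^{10}$. For $\tau \in \Sieg$ we write
\[
	\Lambda_\tau = \ZZ^4 + \tau\ZZ^4\,, \qquad A_\tau = \CC^4/\Lambda_\tau\,.
\]

\begin{lemma}
\label{lem_generic}
Let $\tau_0 \in \Sieg$. For almost every symmetric complex $4 \times 4$ matrix $Y$, the lattice $\Lambda_{\tau_0 + tY}$ is of type 13 for every $t \in \CC^*$ such that $\tau_0 + tY \in \Sieg$.
\end{lemma}

\begin{proof}
For a symmetric matrix $\tau$ define $\Pi_\tau : \CC^4 \times \CC^4 \to \CC^4$ by $\Pi_\tau(a,b) = a + \tau b$. Say that $\xi \in \CC^8$ has \emph{height at most $H$} if it lies in the complex span of three vectors of $\ZZ^8$ of length at most $H$. Suppose that $\tau \in \Sieg$ and that there is $c > 0$ with
\begin{equation}
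\label{eq_height}
	|\Pi_\tau \xi| \geq cH^{-13}|\xi| \quad \text{for all } H \geq 1 \text{ and all } \xi \text{ of height at most } H\,.
\end{equation}
We claim that $\Lambda_\tau$ is of type 13. Let $u$, $W$ and $H$ be as in \eqref{eq_type}, and let $\epsilon$ be the left-hand side of that inequality. We may assume $\epsilon \leq 1/2$. Since $\Pi_\tau$ maps $\RR^8$ isomorphically onto $\CC^4$ and $\ZZ^8$ onto $\Lambda_\tau$, there are $\xi_1, \xi_2 \in \RR^8$, in the span of three integer vectors of length $O(H)$, with $|\Pi_\tau\xi_1 - u| \leq \epsilon$ and $|\Pi_\tau\xi_2 - iu| \leq \epsilon$. Then $\xi = \xi_1 + i\xi_2$ satisfies $|\Pi_\tau\xi| \leq 2\epsilon$ and $|\xi| \geq |\xi_1| \geq 1/(2\|\Pi_\tau\|)$. The claim now follows from \eqref{eq_height}.

Fix a positive integer $N$. Constants $C$ below depend only on $N$ and $\tau_0$. Let $E(H,\eta)$ be the set of symmetric $Y$ with $\|Y\| \leq N$ such that $|\Pi_{\tau_0 + tY}\,\xi| \leq \eta$ for some $t$ with $1/N \leq |t| \leq N$ and some unit vector $\xi$ of height at most $H$. We show that $E(H,\eta)$ has measure at most $CH^{24}\eta^2$ for all $H \geq 1$, and in doing so we may assume that $\eta$ is small.

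There are at most $CH^{24}$ triples of integer vectors to consider. For each triple, the unit vectors in its complex span, taken up to a unimodular factor, form a projective space of complex dimension at most 2. Thus at most $C\eta^{-6}$ pairs $(\xi,t)$ suffice to approximate all the relevant pairs to within $\eta$. If $Y \in E(H,\eta)$ then for one of these finitely many pairs, with $\xi = (a,b)$, we have
\[
	|a + \tau_0 b + tYb| \leq C\eta\,.
\]
As $\xi$ is a unit vector and $\eta$ is small, this forces $|b| \geq 1/C$, and it confines $Yb$ to a ball of radius $C\eta$ in $\CC^4$. For $b \neq 0$ the linear map $Y \mapsto Yb$ from symmetric matrices to $\CC^4$ is surjective, and by compactness it has a right inverse of norm at most $C$ when $1/C \leq |b| \leq 1$. Each pair therefore accounts for a set of measure at most $C\eta^8$, and the stated bound follows.

Consequently $\bigcup_{k \geq 0} E(2^k, c\,2^{-13k})$ has measure at most $Cc^2$, and the intersection of these sets over all $c > 0$ is a null set. If $Y$ avoids this null set for every $N$, then each $\tau = \tau_0 + tY$ with $t \neq 0$ satisfies \eqref{eq_height} for some $c > 0$.
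\end{proof}

\section{Nets and entire maps}
\label{sec_entiremaps}

\noindent
In this section we use Lemma \ref{lem_kronecker} to restrict entire maps. Rosay and Rudin \cite{Rosay:1988} found discrete subsets of $\CC^n$ that no entire map of full rank can avoid, and examples of non-Oka blow-ups along non-compact centres are discussed by Du \cite{Du:2026}. The published idea closest to ours is due to Winkelmann \cite{Winkelmann:2007}, who restricted the Brody curves in a blow-up of an abelian threefold by arranging for the closures of complex lines to meet the centre. We need a quantitative version of this idea that applies to maps of arbitrary growth and persists when the torus is deformed.

Let $T = \CC^d/\Lambda$ be a torus, and for $Z \subset T$ let $\tilde Z$ denote the preimage of $Z$ in $\CC^d$. We call a finite collection of closed complex submanifolds of codimension two in $T$ a \emph{net} if it has the following property. For every point $y \in \CC^d$, every real 4-dimensional subspace $S \subset \CC^d$ and every complex 2-dimensional subspace $P \subset \CC^d$, there are a member $Z$ of the collection and a vector $x \in S$ with $|x| < 1$ such that $y + x \in \tilde Z$ and the tangent space of $\tilde Z$ at $y + x$ is complementary both to $S$ and to $P$.

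For a torus $A$ and $1 \leq i < j \leq m$, let $\pr_{ij} : A^m \to A^2$ be the projection onto the $i$-th and $j$-th factors.

\begin{proposition}
\label{prop_degenerate}
Let $\Lambda \subset \CC^g$ be a lattice of type $\nu$, let $A = \CC^g/\Lambda$, and let $\kappa = \kappa(2g,\nu)$. Let $m \geq 2$ be such that $n = gm$ satisfies $n - 1 > 10(\kappa + 1)$. Suppose that $F : \CC^n \to A^m$ is holomorphic and that for all $i < j$ there is a net in $A^2$ such that $\pr_{ij} \circ F$ lifts holomorphically to the blow-up of $A^2$ along each member of the net. Then $F$ has rank less than $n$ everywhere.
\end{proposition}

The reason for using a high power of $A$ is as follows. If a map of full rank stretches one direction by a large factor $\ell$, then we may expect it to contract some second direction by no more than a factor of about $\ell^{1/(n-1)}$. Both directions are visible in a single copy of $A^2$, where the exponent in Lemma \ref{lem_kronecker} is independent of $n$.

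We begin by making the expectation precise, using the rescaling method of Zalcman \cite{Zalcman:1975} and Brody \cite{Brody:1978}. Let $\BB$ be the open unit ball in $\CC^n$. For a holomorphic map $G : \BB \to \CC^n$ we write $JG = \det dG$, and we write $d'G$ for the derivative with respect to $z_2,\dots,z_n$. Norms of linear maps are operator norms.

\begin{lemma}
\label{lem_rescaling}
Let $n \geq 3$ and let $F : \CC^n \to \CC^n$ be holomorphic with $JF \not\equiv 0$. There are a constant $M$, positive numbers $\ell_k \to \infty$ and holomorphic maps $\psi_k : \BB \to \CC^n$ such that $G = F \circ \psi_k$ and $\ell = \ell_k$ satisfy the following conditions.
\begin{enumerate}[\rm (i)]
\item $\|dG\| \leq M\ell$ on $\BB$.
\item One of the components of $G$ differs from $\ell z_1$ by a constant.
\item $\|d'G\| \leq 16\, \|d'G(0)\|$ on $\BB$.
\item $\|d'G(0)\| \geq \ell^{-5/(n-1)}$.
\end{enumerate}
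\end{lemma}

\begin{proof}
We use the following observation twice. Let $\phi \geq 0$ be continuous on $\overline\BB$ with $\phi(0) > 0$, let $e$ be a positive integer, let $a \in \BB$ maximise $(1 - |z|)^e\phi(z)$, and put $r = (1 - |a|)/2$. Then
\begin{equation}
\label{eq_selection}
	(2r)^e \phi(a) \geq \phi(0)\,, \qquad \phi(a + rz) \leq 2^e\phi(a) \quad \text{for } z \in \BB\,.
\end{equation}

We first control $dG$ without losing too much of the Jacobian. Put
\[
	\Psi_G = \big(|JG|^{n+2}\, \|dG\|\big)^{1/(n+1)^2}\,.
\]
Since $n(n+2) + 1 = (n+1)^2$, we have $|JG|^{1/n} \leq \Psi_G \leq \|dG\|$, and the substitution $z \mapsto a + rz$ multiplies $\Psi_G$ by $r$. We may assume $JF(0) \neq 0$. Apply \eqref{eq_selection} with $e = 1$ to the function $\Psi$ of the map $F(kz)$. We obtain $G(z) = F(k(a + rz))$ with
\[
	R := \Psi_G(0) \geq k\Psi_F(0)/2\,, \qquad \Psi_G \leq 2R \text{ on } \BB\,.
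\]
Write $\|dG(0)\| = \epsilon^{-(n+2)}R$, where $0 < \epsilon \leq 1$. Then $|JG(0)| = \epsilon R^n$, while $|JG| \leq (2R)^n$ on $\BB$. By the Schwarz lemma, $|JG| \geq |JG(0)|/2$ on the ball of radius $\rho = 2^{-n-2}\epsilon$. On this ball the inequality $\Psi_G \leq 2\Psi_G(0)$ gives $\|dG\| \leq M_0\|dG(0)\|$, where $M_0 = 2^{(n+1)^2 + n + 2}$. After replacing $G(z)$ by $G(\rho z)$ we have
\begin{equation}
\label{eq_firststep}
	\|dG\| \leq M_0\|dG(0)\| \text{ on } \BB\,, \qquad \|dG(0)\|\, |JG(0)| = (2^{-n-2}R)^{n+1}\,.
\end{equation}
The last quantity tends to infinity with $k$, and hence so does $\|dG(0)\|$.

Next we arrange (ii). Choose a component $f$ of $G$ for which $L = \|df(0)\|$ is at least $\|dG(0)\|/\sqrt n$. After a unitary change of the variables we have $df(0) = L\, dz_1$. The map
\[
	\chi(z) = \big((f(z) - f(0))/L,\, z_2, \dots, z_n\big)
\]
is tangent to the identity at $0$, and its derivative is bounded on $\BB$ in terms of $n$. By the Cauchy estimates and the inverse function theorem there is $r_0 > 0$, depending only on $n$, such that $\chi$ has a local inverse defined near $r_0\overline\BB$ with $\chi^{-1}(0) = 0$ and $\|d\chi^{-1}\| \leq 2$. Replace $G(z)$ by $G(\chi^{-1}(r_0 z))$ and put $\ell = r_0L$. Then (i) and (ii) hold with $M = 2\sqrt n M_0$, and by \eqref{eq_firststep} both $\ell$ and $\ell\,|JG(0)|$ tend to infinity. By (ii) we have $|JG(0)| \leq \ell\,\|d'G(0)\|^{n-1}$. Thus for large $k$,
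\[
	\|d'G(0)\| \geq \ell^{-2/(n-1)} \geq \ell^{-1}\,.
\]

Finally we apply \eqref{eq_selection} with $e = 4$ to $\phi = \|d'G\|$, obtaining new $a$ and $r$. The map $G(a + rz)$ satisfies (i), (ii) and (iii) with $\ell' = r\ell$ in place of $\ell$. Since $\phi(a) \leq M\ell$, we have $(2r)^4 M\ell \geq \ell^{-1}$. Hence $\ell \leq 4\sqrt M\, \ell'^2$, and in particular $\ell' \to \infty$. The quantity to be estimated in (iv) is
\[
	r\phi(a) \geq \tfrac12 (2r)^4\phi(a) \geq \tfrac12\, \ell^{-2/(n-1)} \geq \tfrac12 \big(4\sqrt M\, \ell'^2\big)^{-2/(n-1)}\,,
\]
which exceeds $\ell'^{-5/(n-1)}$ for large $k$. Discarding finitely many $k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_degenerate}]
Suppose that $F$ has rank $n$ somewhere. Lift $F$ to a map into $\CC^n = (\CC^g)^m$ and let $G = G_k$ and $\ell = \ell_k$ be given by Lemma \ref{lem_rescaling}. We pass to subsequences freely, and all implied constants are independent of $k$.

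After a unitary change of $z_2,\dots,z_n$ we may assume $|\partial_2 G(0)| = \|d'G(0)\|$, where $\partial_j = \partial/\partial z_j$. Choose two of the $m$ factors $\CC^g$ so as to include the factor containing the coordinate in (ii), and a factor in which $\partial_2G(0)$ has the greatest length. We may assume that these factors and this coordinate are independent of $k$. Let $h(z_1,z_2) \in \CC^{2g}$ be the projection of $G(z_1,z_2,0,\dots,0)$ to the two factors, translated by an element of $\Lambda^2 = \Lambda \times \Lambda$ so that $h(0)$ stays bounded. Write
\[
	\partial_1h(0) = au\,, \qquad \partial_2h(0) = bv\,,
\]
with $a, b > 0$ and $|u| = |v| = 1$. By Lemma \ref{lem_rescaling},
\[
	\ell \leq a \leq M\ell\,, \quad b \geq m^{-1/2}\ell^{-5/(n-1)}\,, \quad |\partial_1 h| \leq Ma\,, \quad |\partial_2h| \leq 16\sqrt m\, b\,.
\]
The Schwarz lemma gives $\partial_1h = a(u + O(|z|))$ and $\partial_2h = b(v + O(|z|))$. Integrating first along the $z_1$-axis and then in the $z_2$-direction, we find
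\begin{equation}
\label{eq_taylor}
	h(z) = h(0) + az_1u + bz_2v + O\big(a|z_1|^2 + b|z_2||z|\big)\,.
\end{equation}

Put $\delta = \ell^{-1/(2\kappa+2)}$. Then $\delta^{-2\kappa}/a \leq \delta^2$, and the hypothesis on $n$ ensures that $\delta/b \to 0$. Let $S$ be the subspace given by Lemma \ref{lem_kronecker} for $\Lambda^2$, $\delta$ and $u$. We may assume that $h(0)$, $u$, $v$ and $S$ converge to limits $y_\infty$, $u_\infty$, $v_\infty$ and $S_\infty$. The coordinate singled out in (ii) vanishes on $v_\infty$ and has modulus at least $1/M$ on $u_\infty$. Therefore $u_\infty$ and $v_\infty$ span a complex 2-dimensional subspace $P$.

Consider the net belonging to our two factors. Applied to $(y_\infty,S_\infty,P)$, it provides a submanifold $Z$ and a vector $x_\infty \in S_\infty$ with $|x_\infty| < 1$ such that $q_\infty = y_\infty + x_\infty$ lies in $\tilde Z$. As $\tilde Z$ is transverse to $y_\infty + S_\infty$ at $q_\infty$, for large $k$ there is $x \in S$ with $|x| < 1$ such that $q = h(0) + x$ lies in $\tilde Z$, and $q \to q_\infty$. By Lemma \ref{lem_kronecker} there are $\lambda \in \Lambda^2$ and $\zeta \in \CC$ with $|\zeta| \leq \delta^{-\kappa}$ such that $w = (\zeta u + \lambda - x)/\delta$ has length at most 3. We may assume $w \to w_\infty$. Now define
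\[
	\Phi(\alpha,\beta) = h\Big(\frac{\zeta + \delta\alpha}{a}, \frac{\delta\beta}{b}\Big) + \lambda\,.
\]
For $(\alpha,\beta)$ in any compact subset of $\CC^2$, the arguments of $h$ tend uniformly to zero and the error term in \eqref{eq_taylor} is $o(\delta)$. Hence
\[
	\Phi(\alpha,\beta) = q + \delta\big(w_\infty + \alpha u_\infty + \beta v_\infty + o(1)\big)\,.
\]

Let $f$ be a holomorphic submersion from a neighbourhood of $q_\infty$ to $\CC^2$ whose zero set is $\tilde Z$. Since $f(q) = 0$, the maps $\delta^{-1} f \circ \Phi$ converge uniformly on compact subsets of $\CC^2$ to
\[
	(\alpha,\beta) \mapsto df_{q_\infty}(w_\infty + \alpha u_\infty + \beta v_\infty)\,.
\]
This is an affine automorphism of $\CC^2$, because the tangent space of $\tilde Z$ at $q_\infty$ is complementary to $P$. For large $k$ the map $f \circ \Phi$ therefore has a nondegenerate zero, which is an isolated point of $\Phi^{-1}(\tilde Z)$.

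On the other hand, the map into $A^2$ induced by $\Phi$ factors through $\pr_{ij} \circ F$, where $i$ and $j$ label our two factors, and so it lifts to the blow-up along $Z$. Thus $\Phi^{-1}(\tilde Z)$ is the preimage of the exceptional divisor, and is locally the zero set of a single holomorphic function of two variables. Such a set has no isolated points, and this contradiction proves the proposition.
\end{proof}

\section{Deformations of Oka manifolds}
\label{sec_deformations}

\noindent
We now return to the question of Forstneri\v c and L\'arusson. It remains to construct a single family to whose fibres both Theorem \ref{thm_rational} and Proposition \ref{prop_degenerate} can be applied, according to the arithmetic nature of the parameter.

\begin{lemma}
\label{lem_family}
Let $m \geq 2$ and $\tau_0 \in \Sieg$. There are an open ball $B \subset \Sieg$ centred at $\tau_0$, a projective family $\mathscr X \to B$, and holomorphic maps $p_\tau : X_\tau \to A_\tau^m$ with the following properties for every $\tau \in B$.
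\begin{enumerate}[\rm (a)]
\item The map $p_\tau$ is biholomorphic over the complement of a subvariety of codimension two.
\item For all $i < j$ there is a net in $A_\tau^2$ such that $\pr_{ij} \circ p_\tau$ lifts holomorphically to the blow-up of $A_\tau^2$ along each member of the net.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lefschetz's theorem, the theta functions of order three embed $A_\tau$ in projective space, and they depend holomorphically on $\tau$ (see \cite[Chs.\ 4 and 8]{Birkenhake:2004}). Using the Segre embedding we obtain entire maps $\Theta_\tau : \CC^8 \to \CC^{N+1} \setminus \{0\}$, holomorphic in $\tau \in \Sieg$, that induce embeddings $A_\tau^2 \to \PP^N$.

Let $(y,S,P)$ be a triple as in the definition of a net, with $d = 8$. Say that a linear map $\phi : \CC^{N+1} \to \CC^2$ \emph{catches} this triple at $\tau$ if there is $x \in S$ with $|x| < 1$ such that $\phi \circ \Theta_\tau$ vanishes at $y + x$ and its derivative there is bijective both on $S$ and on $P$. By the implicit function theorem this is an open condition on $(\tau,\phi,y,S,P)$.

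Every triple is caught at $\tau_0$ by some $\phi$. Indeed, in suitable complex linear coordinates $S = \CC^s \times \RR^{4-2s} \times \{0\}$ with $0 \leq s \leq 2$, and by combining the real coordinates in pairs we find a complex linear map $\CC^8 \to \CC^2$ that is bijective on $S$. Failure of bijectivity is a real algebraic condition, so a generic complex linear map is bijective on both $S$ and $P$. Since $\Theta_{\tau_0}$ induces an immersion into $\PP^N$, we can choose $\phi$ so that $\phi \circ \Theta_{\tau_0}$ vanishes at $y$ and has such a map as its derivative there.

For $\tau$ near $\tau_0$ we need only consider points $y$ in a fixed closed ball containing a fundamental domain for each $\Lambda_\tau^2$. By compactness there are nonempty open sets $U_1,\dots,U_K$ of linear maps and a ball $B$ centred at $\tau_0$ such that, for any choice of $\phi_k \in U_k$ and any $\tau \in B$, every triple is caught at $\tau$ by one of $\phi_1,\dots,\phi_K$.

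For each index $\alpha = (i,j,k)$, where $1 \leq i < j \leq m$ and $1 \leq k \leq K$, choose $\phi_\alpha \in U_k$. The two components of $\phi_\alpha$, pulled back by $\pr_{ij}$, are sections $f_\alpha, g_\alpha$ of a line bundle on $A_\tau^m$. They move in linear systems without base points. By repeated use of Bertini's theorem we may choose them so that, at each point of $A_{\tau_0}^m$, those of the sections $f_\alpha, g_\alpha$ that vanish have linearly independent derivatives. After shrinking $B$ the same is true for all $\tau \in B$. For fixed $i < j$, the zero sets of the $\phi_\alpha$ in $A_\tau^2$ are then smooth of codimension two and form a net.

Now define
\[
	X_\tau = \Big\{ \big(z, ([s_\alpha : t_\alpha])_\alpha\big) \in A_\tau^m \times \prod_\alpha \PP^1 : s_\alpha g_\alpha(z) = t_\alpha f_\alpha(z) \text{ for all } \alpha \Big\}\,.
\]
Let $p_\tau$ be the projection to $A_\tau^m$, and let $\mathscr X$ be the union of the $X_\tau$ over $\tau \in B$, regarded as a closed subvariety of some $B \times \PP^r$. Given a point $(\tau,z)$, let $I$ be the set of $\alpha$ for which $f_\alpha$ and $g_\alpha$ both vanish there. Near this point the equation with index $\alpha \notin I$ determines $[s_\alpha : t_\alpha]$ holomorphically. In local trivialisations, the entries of $\tau$ on and above the diagonal and the functions $f_\alpha, g_\alpha$ with $\alpha \in I$ form part of a coordinate system. Thus over a neighbourhood of $(\tau,z)$, the space $\mathscr X$ is the product of an open subset of $B$, a polydisc, and $|I|$ copies of a bidisc blown up at its centre. It follows that $\mathscr X$ is a manifold and that $\mathscr X \to B$ is a proper submersion. Each $X_\tau$ is connected because $p_\tau$ is surjective with connected fibres. Properties (a) and (b) are immediate from the defining equations.
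\end{proof}

We can now state and prove our main result.

\begin{theorem}
\label{thm_main}
There is a projective family $\mathscr X \to B$ over an open ball $B \subset \CC^{10}$, with centre $\tau_0$, that has the following properties.
\begin{enumerate}[\rm (a)]
\item The Oka locus is a dense $G_\delta$ subset of $B$ containing $\tau_0$.
\item For almost every $\tau \in B$ the fibre $X_\tau$ is not dominable.
\item For almost every complex line $L$ through $\tau_0$, no fibre $X_\tau$ with $\tau \in L \cap B$ and $\tau \neq \tau_0$ is dominable.
\end{enumerate}
In particular, there is a projective family over the disc whose central fibre is Oka and none of whose other fibres is Oka.
\end{theorem}

\begin{proof}
Let $\tau_0$ be $i$ times the identity matrix. Choose $m$ with $4m - 1 > 10(\kappa(8,13) + 1)$, and let $\mathscr X \to B$ be the family given by Lemma \ref{lem_family}.

If the entries of $\tau \in B$ lie in $\QQ(i)$, then $\Lambda_\tau^m \subset \QQ(i)^{4m}$, and $X_\tau$ is Oka by Theorem \ref{thm_rational}. Such $\tau$ are dense in $B$ and include $\tau_0$. The Oka locus of any family is a $G_\delta$ set \cite{Larusson:2012}, so (a) follows.

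Suppose that $\Lambda_\tau$ is of type 13 and that $f : \CC^{4m} \to X_\tau$ is holomorphic. By Lemma \ref{lem_family}(b), Proposition \ref{prop_degenerate} applies to $p_\tau \circ f$, which therefore has rank less than $4m$ everywhere. As $p_\tau$ is biholomorphic on a dense open subset of $X_\tau$, the same is true of $f$. Thus $X_\tau$ is not dominable. Lemma \ref{lem_generic} now gives (c), and its special case $t = 1$ gives (b). The last assertion follows by restricting the family to a disc $L \cap B$ as in (c).
\end{proof}

An $F_\sigma$ set of measure zero is meagre, so the Oka locus in Theorem \ref{thm_main} is not even a countable union of closed sets. Since projective Oka manifolds are elliptic \cite[Thm.\ 1.1]{Forstneric:2025}, the theorem also applies to a range of related properties.

\begin{corollary}
No property of complex manifolds that follows from ellipticity and implies dominability is open in all projective families, and no such property is closed in all projective families.
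\end{corollary}

For a projective manifold $X \subset \PP^r$ and a field automorphism $\iota$ of $\CC$, let $X^\iota$ be the manifold obtained by applying $\iota$ to the coefficients of the equations of $X$. The contrast between category and measure in Theorem \ref{thm_main} has the following consequence.

\begin{corollary}
There are a projective Oka manifold $X$ and a field automorphism $\iota$ of $\CC$ such that $X^\iota$ is not dominable.
\end{corollary}

\begin{proof}
The embedding $\mathscr X \subset B \times \PP^r$ induces a holomorphic map $h$ from $B$ to a Hilbert scheme of $\PP^r$, which we regard as a closed subscheme of a projective space over $\QQ$. For each homogeneous polynomial $Q$ with rational coefficients, the set of $\tau$ such that $Q$ vanishes at $h(\tau)$ is either $B$ or a proper subvariety of $B$. The union $E$ of the proper subvarieties that arise is meagre and has measure zero. By Theorem \ref{thm_main} and Baire's theorem there are $\tau, \tau' \in B \setminus E$ such that $X_\tau$ is Oka and $X_{\tau'}$ is not dominable. The points $h(\tau)$ and $h(\tau')$ satisfy the same homogeneous equations over $\QQ$. Hence they lie in a common standard affine chart, and matching their coordinates defines an isomorphism between two finitely generated subfields of $\CC$. This extends to an automorphism $\iota$ of $\CC$, and then $X_\tau^\iota = X_{\tau'}$.
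\end{proof}

Thus no condition depending only on the underlying abstract scheme can characterise the projective manifolds that are Oka, elliptic or dominable.

We have made no attempt to keep the dimension small. Since $\kappa(8,13) = 42840$, we may take $m = 110000$, and products with projective spaces then give examples in every dimension from $440000$ on. Sharper estimates would lower this bound, but the proof of Proposition \ref{prop_degenerate} depends on having many factors. I do not know whether the Oka property is open in families of projective threefolds.

\end{document}
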